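\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\as}{\mathrm{a}}
\newcommand{\sy}{\mathrm{s}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Linear estimates for dyadic shifts]{Two sided linear estimates for dyadic shifts of arbitrary complexity}
\author{Claude}
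\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a Banach space every antisymmetric dyadic shift is bounded linearly by the norm of the Hilbert transform, and every symmetric one by the UMD constant, with linear growth in the complexity. For self-similar shifts we prove the reverse inequalities. This extends the two sided estimate of Domelevo and Petermichl from one shift to a whole class, corrects its constant, and gives dyadic models of the Hilbert transform for which the two sides are arbitrarily close. We also bound every Calder\'on--Zygmund operator by a multiple of the sum of the two constants.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Banach space and $1<p<\infty$. Write $h_p$ for the norm of the Hilbert transform $\cH$ on $X$-valued $L^p$, and $m_p$ for the UMD--$p$ constant of $X$. By the theorems of \textsc{Burkholder} \cite{Bur} and \textsc{Bourgain} \cite{Bou}, these numbers are finite for the same spaces, and
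\begin{equation}\label{eq:quadratic}
h_p\lesssim m_p^2,\qquad m_p\lesssim h_p^2 .
\end{equation}
The UMD conjecture asked whether the squares can be removed. \textsc{Lorist}--\textsc{van Neerven} \cite{LN} have recently shown that both are sharp. So there are two different scales, and for a given singular operator one has to ask which of them governs its norm.

\textsc{Domelevo}--\textsc{Petermichl} \cite{DP} considered this question for the dyadic shift $\cS_0:h_{I_\pm}\mapsto\pm h_{I_\mp}$. With $s_p$ its norm and $G$ the Catalan constant, their main theorems state that
\begin{equation}\label{eq:DP}
h_p\le s_p\le c_0^{-1}h_p,\qquad c_0=8G/\pi^2,\quad c_0^{-1}\approx1.347 .
\end{equation}

In this paper we treat all cancellative shifts, in any dimension. For a normalized shift $\cS$ whose pieces involve $k$ generations we prove
\begin{equation}\label{eq:intro}
\|\cS\|\le 5k\,h_p\ \text{ if $\cS$ is antisymmetric},\qquad
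\|\cS\|\le 2k\,m_p\ \text{ if $\cS$ is symmetric}.
\end{equation}
If $\cS$ is self-similar, we also bound $h_p$ and $m_p$ by $\|\cS\|$, with coefficients read off from the action of $\cS$ on scalar $L^2$. This determines the order of $\|\cS\|$ for every self-similar shift. In particular, \emph{every} nonzero antisymmetric self-similar shift has norm comparable to $h_p$. A further consequence is the estimate $\|T\|\lesssim h_p+m_p$ for all Calder\'on--Zygmund operators $T$, where $h_p$ alone suffices for antisymmetric $T$ and $m_p$ alone for symmetric $T$.

\para{History of linear bounds.}
\textsc{Geiss}--\textsc{Montgomery-Smith}--\textsc{Saksman} \cite{GMS} proved that nontrivial smooth homogeneous multipliers have norm comparable to $m_p$ if they are even and to $h_p$ if they are odd. They also treated matrix transforms of stochastic integrals. \textsc{Os\c{e}kowski}--\textsc{Yaroslavtsev} \cite{OY} identified $h_p$ as the best constant for orthogonal martingales under weak differential subordination, and the sum $h_p+m_p$ appears in their work when orthogonality is dropped.

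General Calder\'on--Zygmund operators are bounded in UMD spaces by a theorem of \textsc{Figiel} \cite{Fig}. They are averages of shifts and paraproducts by \textsc{Hyt\"onen}'s extension \cite{H1,H2} of \textsc{Petermichl}'s representation of $\cH$ \cite{Pet}. For shifts, \textsc{H\"anninen}--\textsc{Hyt\"onen} \cite{HH} obtained the bound $Ck\,m_p^2$; the classical shift had been estimated by \textsc{Petermichl}--\textsc{Pott} \cite{PP}. For symmetric shifts on the line, \textsc{Pott}--\textsc{Stoica} \cite{PS} obtained $Ck2^{k/2}m_p$. They deduced a linear bound for operators with even kernel, vanishing paraproducts and H\"older exponent larger than $1/2$. The second half of \eqref{eq:intro} removes their exponential factor, and we remove their restrictions on the paraproducts and on the exponent.

\para{The choice of the dyadic model.}
It is emphasized in \cite{DP} that $\cS_0$ is antisymmetric and time faithful, that is, it preserves each generation of Haar functions. We construct shifts $\cH_k$ with these two properties such that, for all $X$ and $p$,
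\[
(1-7\cdot4^{-k})\,h_p\le\|\cH_k\|\le h_p .
\]
Already for $k=3$ the two sides differ by a factor less than $1.13$. The operator $c_0^{-1}\cH_2$ is $\cS_0$ restricted to every other generation.

\para{The lower bound.}
As in \cite{DP}, the words upper and lower refer to the Hilbert transform, so the lower bound is \eqref{eq:intro}. We use the high frequency modulation of \cite{Bou} and the idea of \cite{DP} of testing $\cH$ on arcs in the weak form. The new step is a sampling procedure. To choose a descendant of a cube, we first draw three candidates independently, and then let an angle select one of them. The Hilbert transform in this angle acts on three points only, whatever the complexity. A predictable multiplier that depends on the candidates then reproduces an arbitrary antisymmetric kernel on average. For symmetric kernels two candidates suffice. That case is a relative of the decoupling argument of \textsc{McConnell} \cite{Mc}; decoupling was applied to shifts in \cite{HH}.

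\para{The upper bound.}
Following the strategy of \cite{DP}, we extract a planar Brownian motion from the dyadic tree. We do this from long blocks of generations, on which the shift has no memory, so that the ordinary central limit theorem applies. The limit is one of the transforms studied in \cite{GMS}.

\para{Quantitative estimates when $X=\R$.}
The constant on the right of \eqref{eq:DP} needs a correction. An explicit example gives, for $X=\R$ and $p=4$,
\[
s_4\ge 1+2^{1/4}+2^{1/2}>3.6,\qquad\text{whereas}\qquad c_0^{-1}h_4<3.3 .
\]
We prove that the linear estimate holds with $2c_0^{-1}\approx2.694$, and that no constant below $\pi/(2\log2)\approx2.266$ is possible. We do not determine the best constant for $\cS_0$ within this range. Our proofs do not rely on the results of \cite{DP}.

\section{Definitions and statements of the main results}

Throughout, $X\ne\{0\}$ is a real UMD space, $1<p<\infty$ and $1/p+1/q=1$. For an operator $T$ on real functions, $\|T\|_{p,X}$ is the norm of its tensor extension to $L^p_X$, and $\|T\|_2$ is its norm on scalar $L^2$. We put
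\[
T^{\as}=\tfrac12(T-T^*),\qquad T^{\sy}=\tfrac12(T+T^*).
\]
On $\T=\R/\Z$ the Hilbert transform is the multiplier $-i\operatorname{sign}(\nu)$. Its norm $h_p$ is the same on $\R$, on $\T$, and on the functions of mean zero on $\T$ \cite[Lemma 2.2]{GMS}. The UMD--$p$ constant $m_p$ is the best constant in
\[
\Big\|\sum_{n=1}^N\alpha_n\,\dd_nf\Big\|_p\le m_p\|f_N\|_p,\qquad \dd_nf=f_n-f_{n-1},
\]
over all $X$-valued martingales and all signs $\alpha_n$. Dyadic martingales give the same constant, and both $h_p$ and $m_p$ are unchanged when $(p,X)$ is replaced by $(q,X^*)$; see \cite{HNVW}. All these norms are suprema over the finite dimensional subspaces of $X$. In the proofs we therefore assume $\dim X<\infty$.

Let $\cD$ be the dyadic cubes of $\R^d$ and $Q_0=[0,1)^d$. A cube of side $2^{-n}$ has generation $n$, and $\cD_k(Q)$ is the set of descendants of $Q$ that lie $k$ generations below $Q$. For an interval $I$ with left and right halves $I_-$ and $I_+$, let $\varepsilon_I=\one_{I_+}-\one_{I_-}$ and $h_I=|I|^{-1/2}\varepsilon_I$.

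\begin{definition}
A \emph{shift of depth $k$} is an operator
\[
\cS=\sum_{Q\in\cD}\cS_Q,\qquad \cS_Qf(x)=\frac{\one_Q(x)}{|Q|}\int_Qa_Q(x,y)f(y)\,\dd y,
\]
where $a_Q$ is real, is constant on $R\times R'$ for $R,R'\in\cD_k(Q)$, has mean zero on $Q$ in each variable, and $|a|_\infty:=\sup_Q\|a_Q\|_\infty<\infty$. The shift is \emph{self-similar with period $r$} if $a_Q$, transported to $Q_0\times Q_0$ by translation and dilation, depends only on the generation of $Q$ modulo $r$.
\end{definition}

A cancellative Haar shift with parameters $(i,j)$ has depth $\max(i,j)+1$. The operators $\cS^{\as}$ and $\cS^{\sy}$ are the shifts whose kernels $a^{\as}$ and $a^{\sy}$ are the antisymmetric and symmetric parts of $a$. Both $\cS_0$ and the classical shift $\cS_{\rm cl}:h_I\mapsto(h_{I_+}-h_{I_-})/\sqrt2$ are self-similar of depth $2$ and period $1$.

We attach three numbers to a shift:
\begin{equation}\label{eq:numbers}
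\mu=\|\cS^{\as}\|_2,\qquad [\lambda-\sigma,\lambda+\sigma]=\text{the convex hull of the $L^2$ spectrum of }\cS^{\sy}.
\end{equation}

Finally we define the models $\cH_k$, $k\ge2$. Cut $\T$ into the arcs $A_j=[j2^{-k},(j+1)2^{-k})$ and let $\cP$ average over them. Identify the descendant $I_{\epsilon_0\dots\epsilon_{k-1}}$ of an interval $I$, reached by taking successively the halves $\epsilon_0,\dots,\epsilon_{k-1}$, with the arc $A_j$, where
\begin{equation}\label{eq:coding}
j=\sum_{l=0}^{k-1}j_l2^l,\qquad j_l\in\{0,1\},\qquad \epsilon_l=(-1)^{j_l}.
\end{equation}
Then $\cH_k$ is the shift on $\R$ whose piece on $I$ is $\cP\cH\cP$ if $k$ divides the generation of $I$, and $0$ otherwise. It is self-similar of depth $k$ and period $k$.

\subsection{Results}

The first theorem is the upper bound. For $\cS_0$ we have $\mu=1$, so it contains the left half of \eqref{eq:DP}.

\begin{theorem}\label{T:upper}
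For every self-similar shift $\cS$,
\[
\max\{|\lambda|,\ \mu\,h_p,\ \sigma\,m_p\}\le\|\cS\|_{p,X}.
\]
\end{theorem}

The lower bound needs no self-similarity.

\begin{theorem}\label{T:lower}
For every shift $\cS$ of depth $k$, on any dyadic grid of $\R^d$,
\[
\|\cS\|_{p,X}\le k\,\big(5\,|a^{\as}|_\infty\,h_p+2\,|a^{\sy}|_\infty\,m_p\big).
\]
\end{theorem}

\begin{corollary}\label{C:two}
There is $C=C(d,k,r)$ such that every self-similar shift of depth $k$ and period $r$ satisfies
\[
\tfrac13\big(|\lambda|+\mu h_p+\sigma m_p\big)\le\|\cS\|_{p,X}\le C\big(|\lambda|+\mu h_p+\sigma m_p\big).
\]
For the classical shift, $\max\{h_p,m_p\}\le\|\cS_{\rm cl}\|_{p,X}\le10h_p+4m_p$.
\end{corollary}

In view of \cite{LN}, the norm of the classical shift is thus comparable neither to $h_p$ nor to $m_p$. The next result concerns the numerical constants.

\begin{theorem}\label{T:constants}
\begin{enumerate}
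\item[(i)] The shift $\cH_k$ is antisymmetric, commutes with the dyadic conditional expectations, and satisfies
\[
(1-7\cdot4^{-k})\,h_p\le\|\cH_k\|_{p,X}\le h_p .
\]
\item[(ii)] We have $h_p\le\|\cS_0\|_{p,X}\le2c_0^{-1}h_p$.
\item[(iii)] We have $\|\cS_0\|_{p,\R}\ge(2^{1/q}-1)/(2^{1/p}-1)$. Consequently, $2c_0^{-1}$ in \textup{(ii)} cannot be replaced by a number smaller than $\pi/(2\log2)$.
\end{enumerate}
\end{theorem}

Fix $0<\delta\le1$. A Calder\'on--Zygmund operator is an operator $T$, bounded on real $L^2(\R^d)$, whose kernel off the diagonal satisfies $|K(x,y)|\le C_K|x-y|^{-d}$ and
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le C_K\frac{|x-x'|^\delta}{|x-y|^{d+\delta}}
\]
for $|x-y|>2|x-x'|$. With the least such $C_K$, put $\|T\|_{CZ}=\|T\|_2+C_K$.

\begin{theorem}\label{T:CZ}
For every Calder\'on--Zygmund operator $T$,
\[
\|T\|_{p,X}\le C\,\big(\|T^{\as}\|_{CZ}\,h_p+\|T^{\sy}\|_{CZ}\,m_p\big),
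\]
where $C=C(d,\delta,p)$. If $T1=T^*1=0$, then $C$ does not depend on $p$.
\end{theorem}

Both terms are needed. Indeed, $\cH$ has norm $h_p$, the difference of the squares of the planar Riesz transforms has norm $m_p$ \cite{GMS}, and neither number controls the other linearly \cite{LN}. By \eqref{eq:quadratic}, the theorem contains the bound $Cm_p^2$ and also gives $Ch_p^2$. On the spaces of \cite{LN} with $m_2\approx n$ and $h_2\approx\sqrt n$, it replaces the bound $Cm_2^2\approx n^2$ by $Cn$, and by $C\sqrt n$ for antisymmetric $T$.

\section{Grouping the dyadic generations}\label{S:grouping}

Let $\Omega$ be a finite set with the uniform probability. For a function $f$ on $\Omega^N$, let $f_n$ be its conditional expectation given the first $n$ coordinates, and write $x_{<n}=(x_1,\dots,x_{n-1})$. A \emph{kernel transform} is an operator
\begin{equation}\label{eq:kt}
Tf(x)=\sum_{n=1}^N\E^t\,a_n(x_{<n};x_n,t)\,f_n(x_{<n},t),
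\end{equation}
where each $a_n(x_{<n};s,t)$ is real and has mean zero in $s\in\Omega$ and in $t\in\Omega$. Here $\E^t$ is the average in $t$. One may replace $f_n$ by $\dd_nf$ in \eqref{eq:kt}. For $g:\Omega^N\to X^*$,
\begin{equation}\label{eq:weak}
\E\langle Tf,g\rangle=\sum_{n=1}^N\E^{x_{<n}}\E^{s,t}\,a_n(x_{<n};s,t)\,\big\langle f_n(x_{<n},t),g_n(x_{<n},s)\big\rangle .
\end{equation}

We use the usual separation of scales. Split a shift of depth $k$ into $k$ parts, according to the generation of $Q$ modulo $k$. Within one part, the pieces $\cS_Q$ act on mutually orthogonal subspaces of $L^2$ and have norm at most $|a|_\infty$. Their sum therefore converges strongly in $L^2$, and by Fatou's lemma it suffices to estimate finite sums.

Such a finite sum acts separately on finitely many disjoint cubes of one generation, which we take in the same residue class. In each of these cubes, let $x_n$ record the $n$-th group of $k$ consecutive choices of a child. The sum becomes a conditional expectation followed by a kernel transform, with $|\Omega|=2^{dk}$ and with the kernels $a_Q$.

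\section{First $L^p$ estimates}

For $F\in L^p_X(\T^M)$, let $\dd_nF$ be the martingale differences for the coordinate filtration, and let $\cH_{\theta_n}$ be the Hilbert transform in the $n$-th variable. The first inequality below is \textsc{Bourgain}'s transference argument \cite{Bou}, with predictable multipliers added.

\begin{lemma}\label{L:transfer}
Let $v_n=v_n(\theta_1,\dots,\theta_{n-1})$ be simple functions with values in $[-1,1]$. Then
\[
\Big\|\sum_{n=1}^Mv_n\cH_{\theta_n}\dd_nF\Big\|_p\le h_p\|F\|_p,\qquad
\Big\|\sum_{n=1}^Mv_n\,\dd_nF\Big\|_p\le m_p\|F\|_p .
\]
\end{lemma}

\begin{proof}
By convexity in the finitely many values of the $v_n$, we may assume $v_n=\pm1$. The functions $\one_{\{v_n=1\}}\dd_nF$ and $\one_{\{v_n=-1\}}\dd_nF$ are consecutive differences for a refined filtration. This proves the second inequality.

For the first, suppose to begin with that all $v_n=1$. By density, let $F$ be a trigonometric polynomial. Choose positive integers $l=(l_1,\dots,l_M)$ increasing so fast that, for each frequency $\nu\ne0$ of $F$, the number $\nu\cdot l$ has the sign of the last nonzero coordinate of $\nu$. The Hilbert transform of $\psi\mapsto F(\theta+l\psi)$ is then
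\[
\psi\mapsto\Big(\sum_n\cH_{\theta_n}\dd_nF\Big)(\theta+l\psi).
\]
Apply the bound $h_p$ in $\psi$ and integrate its $p$-th power in $\theta$.

For general signs, put $\Psi(\theta)=(v_1\theta_1,\dots,v_M\theta_M)$. This is a bijection of $\T^M$ that preserves the measure and the filtration. Write $F=\widetilde F\circ\Psi$. Since $\cH$ anticommutes with reflection,
\[
v_n\cH_{\theta_n}\dd_nF=(\cH_{\theta_n}\dd_n\widetilde F)\circ\Psi ,
\]
and the previous case applies to $\widetilde F$.
\end{proof}

\begin{lemma}\label{L:arcs}
Cut $\T$ into the arcs $A_j=[j/n,(j+1)/n)$, $j\in\Z/n\Z$. Then $(\cH\one_{A_j},\one_{A_l})$ is an odd function of $l-j\in\Z/n\Z$. Its value $\eta_n$ at $l-j=1$ satisfies $\eta_3>1/10$ and $\eta_4=G/\pi^2$.
\end{lemma}

\begin{proof}
By Parseval's formula,
\[
(\cH\one_{A_j},\one_{A_l})=\frac2{\pi^2}\sum_{\nu\ge1}\frac{\sin^2(\pi\nu/n)\,\sin(2\pi\nu(l-j)/n)}{\nu^2}.
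\]
Hence $\eta_4=\pi^{-2}(1-3^{-2}+5^{-2}-\cdots)$ and
\[
\eta_3=\frac{3\sqrt3}{4\pi^2}\Big(1-\frac1{2^2}+\frac1{4^2}-\frac1{5^2}+\cdots\Big)>0.131\cdot0.772>\frac1{10}.\qedhere
\]
\end{proof}

\section{Proof of the Upper Bound (Theorem \ref{T:upper})}

\subsection{Transforms of stochastic integrals}
Let $W$ be a planar Brownian motion. For a real $2\times2$ matrix $A$, let $\gamma(A)$ be the best constant in
\begin{equation}\label{eq:gamma}
\Big\|\int_0^\infty\Phi\cdot A\,\dd W\Big\|_p\le\gamma(A)\Big\|\int_0^\infty\Phi\cdot\dd W\Big\|_p ,
\end{equation}
where $\Phi$ is $X^2$-valued, predictable for the filtration of $W$, and $\E(\int|\Phi|^2\dd t)^{p/2}<\infty$.

Since $\dim X<\infty$, both sides are continuous in $\Phi$ by the Burkholder--Davis--Gundy inequality. Step processes on equidistant grids, whose values are bounded continuous functions of the preceding increments, are dense among these $\Phi$. By Brownian scaling, $\gamma(A)$ is therefore also the best constant in
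\begin{equation}\label{eq:gauss}
\Big\|\sum_{j=1}^N\Phi_j(Z_{<j})\cdot AZ_j\Big\|_p\le\gamma(A)\Big\|\sum_{j=1}^N\Phi_j(Z_{<j})\cdot Z_j\Big\|_p .
\end{equation}
Here the $Z_j$ are independent standard Gaussian vectors in $\R^2$, and the $\Phi_j$ are bounded, continuous and $X^2$-valued.

\begin{lemma}\label{L:gamma}
We have
\[
2\gamma(A)\ge\max\big\{|A_{11}+A_{22}|,\ |A_{12}-A_{21}|\,h_p,\ |A_{11}-A_{22}|\,m_p\big\}.
\]
\end{lemma}

\begin{proof}
Let $J$ be the rotation by $\pi/2$ and $D=\operatorname{diag}(1,-1)$. Clearly $\gamma(\mathrm{Id})=1$, and $\gamma(D)=m_p$ by \cite[Theorem 3.1]{GMS}. The inequality $\gamma(J)\ge h_p$ is classical. Indeed, let $f$ be a trigonometric polynomial of mean zero, extended harmonically, and let $\tau$ be the exit time from the unit disc. It\^o's formula and the Cauchy--Riemann equations give
\[
f(W_\tau)=\int_0^\tau\nabla f(W)\cdot\dd W,\qquad \cH f(W_\tau)=-\int_0^\tau\nabla f(W)\cdot J\,\dd W,
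\]
and $W_\tau$ is uniformly distributed on the circle.

The function $\gamma$ is a seminorm. It is invariant under orthogonal conjugation, because $OW$ is a Brownian motion with the same filtration when $O$ is orthogonal. Expand $A$ in the basis $\mathrm{Id},J,D,JD$. Conjugation by these four matrices multiplies the basis elements by the signs
\[
(+,+,+,+),\quad(+,+,-,-),\quad(+,-,+,-),\quad(+,-,-,+).
\]
Each of the four components of $A$ is thus an average of signed conjugates of $A$, and has seminorm at most $\gamma(A)$. The first three components give the claim.
\end{proof}

\subsection{Independent blocks}
Let $\cS$ be self-similar of depth $k$ and period $r$. Call a cube \emph{admissible} if $r$ divides its generation. Let $\phi,\psi$ be orthonormal finite linear combinations of Haar functions, and put
\[
A=\begin{pmatrix}(\cS\phi,\phi)&(\cS\phi,\psi)\\(\cS\psi,\phi)&(\cS\psi,\psi)\end{pmatrix}.
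\]

\begin{lemma}\label{L:clt}
We have $\gamma(A)\le\|\cS\|_{p,X}$.
\end{lemma}

\begin{proof}
We first move the functions into $Q_0$. Take $n\in r\Z$ so negative that $\phi$ and $\psi$ have mean zero on all cubes of generation $n+k$. They are annihilated by $\cS_Q$ whenever $Q$ has generation at most $n$. So $\cS$ acts separately on the finitely many cubes of generation $n$ that carry them. Translate these cubes to distinct dyadic subcubes of one admissible cube, and map that cube onto $Q_0$, normalizing in $L^2$. By self-similarity, this preserves $A$ and the orthonormality. We may thus assume that $\phi,\psi$ are supported in $Q_0$ and have mean zero on all cubes of generation $k$.

For an admissible cube $R$, let $\phi_R$ be the copy of $\phi$ on $R$, without normalization. Only the pieces $\cS_Q$ with $Q\subset R$ act on it. Hence
\begin{equation}\label{eq:copy}
\cS(\phi_R)=(\cS\phi)_R,\qquad\cS(\psi_R)=(\cS\psi)_R .
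\end{equation}
Choose a positive $M\in r\Z$ such that $\phi,\psi,\cS\phi,\cS\psi$ are constant on the cubes of generation $M$. On the probability space $Q_0$, let $Ux=2^Mx\bmod\Z^d$ and
\[
\xi_i=(\phi,\psi)\circ U^i,\qquad\xi_i'=(\cS\phi,\cS\psi)\circ U^i,\qquad i\ge0 .
\]
The $\R^4$-valued variables $(\xi_i,\xi_i')$ are independent, identically distributed, bounded and centered. Their covariances satisfy $\E\,\xi_i\xi_i^{\top}=\mathrm{Id}$ and $\E\,\xi_i'\xi_i^{\top}=A$. An $X^2$-valued function $c$ of $\xi_0,\dots,\xi_{i-1}$ is constant on the cubes of generation $iM$. With all functions extended by zero outside $Q_0$, \eqref{eq:copy} gives $\cS(c\cdot\xi_i)=c\cdot\xi_i'$.

For $L\ge1$ put
\[
(Y_j,Y_j')=L^{-1/2}\sum_{(j-1)L\le i<jL}(\xi_i,\xi_i').
\]
For $\Phi_j$ as in \eqref{eq:gauss} it follows that
\[
\Big\|\sum_{j=1}^N\Phi_j(Y_{<j})\cdot Y_j'\Big\|_p\le\|\cS\|_{p,X}\Big\|\sum_{j=1}^N\Phi_j(Y_{<j})\cdot Y_j\Big\|_p .
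\]
As $L\to\infty$, the vectors $(Y_j,Y_j')$ converge jointly in law to independent centered Gaussian vectors $(Z_j,Z_j')$ with the same covariance. All their moments are bounded uniformly in $L$, so the inequality passes to the limit. Finally $\E(Z_j'\mid Z_1,\dots,Z_N)=AZ_j$. Taking this conditional expectation on the left gives \eqref{eq:gauss} with the constant $\|\cS\|_{p,X}$.
\end{proof}

\subsection{End of the proof}
Lemmas \ref{L:gamma} and \ref{L:clt} show that $\|\cS\|_{p,X}$ dominates each of
\[
|(\cS^{\as}\phi,\psi)|\,h_p,\qquad
\tfrac12\big|(\cS^{\sy}\phi,\phi)-(\cS^{\sy}\psi,\psi)\big|\,m_p,\qquad
\tfrac12\big|(\cS^{\sy}\phi,\phi)+(\cS^{\sy}\psi,\psi)\big| .
\]
By density this holds for all orthonormal pairs in real $L^2(\R^d)$. Since $\cS^{\as}\phi\perp\phi$, the supremum of the first expression is $\mu h_p$. If $\sigma>0$, take $\phi$ and $\psi$ in the spectral subspaces of $\cS^{\sy}$ for small disjoint neighborhoods of $\lambda+\sigma$ and $\lambda-\sigma$. The other two expressions then approach $\sigma m_p$ and $|\lambda|$. If $\sigma=0$, any pair gives these values. Theorem \ref{T:upper} is proved. \qed

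\section{Proof of the Lower Bound (Theorem \ref{T:lower})}

By Section \ref{S:grouping}, applied to $\cS^{\as}$ and $\cS^{\sy}$, it suffices to prove the following lemma. Its constants do not depend on the size of $\Omega$.

\begin{lemma}\label{L:kernel}
Let $T$ be a kernel transform with $|a_n|\le1$. If all kernels are antisymmetric in $(s,t)$, then $\|T\|_{p,X}\le5h_p$. If all are symmetric, then $\|T\|_{p,X}\le2m_p$.
\end{lemma}

\begin{proof}
Fix $f:\Omega^N\to X$ and $g:\Omega^N\to X^*$. We begin with the antisymmetric case.

\para{Three candidates.}
We generate $x\in\Omega^N$ from $\theta\in\T^{2N}$. By means of $|\Omega|^3$ equal arcs, the angle $\theta_{2n-1}$ chooses a uniformly distributed triple $(\omega_n^j)_{j\in\Z/3\Z}\in\Omega^3$. Repetitions are allowed. With $A_0,A_1,A_2$ the three arcs of Lemma \ref{L:arcs}, set
\[
x_n=\omega_n^j\quad\text{if }\theta_{2n}\in A_j .
\]
The $x_n$ are independent and uniform. So $F(\theta)=f(x)$ and $\Gamma(\theta)=g(x)$ have the distributions of $f$ and $g$. Their conditional expectations given $\theta_1,\dots,\theta_{2n}$ are $F_{2n}=f_n(x_{<n},x_n)$ and $\Gamma_{2n}=g_n(x_{<n},x_n)$. Define the multipliers
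\[
v_{2n-1}=0,\qquad v_{2n}=\frac13\sum_{j\in\Z/3\Z}a_n(x_{<n};\omega_n^{j+1},\omega_n^j).
\]
They are predictable, simple and bounded by $1$.

\para{The identity in the weak form.}
Fix $n$ and $\theta_1,\dots,\theta_{2n-2}$. Abbreviate
\[
u=f_n(x_{<n},\cdot),\qquad w=g_n(x_{<n},\cdot),\qquad a=a_n(x_{<n};\cdot,\cdot),\qquad\omega^j=\omega_n^j .
\]
As a function of $\theta_{2n}$, the difference $\dd_{2n}F$ equals $\sum_ju(\omega^j)\one_{A_j}$ minus a constant, and $\Gamma_{2n}=\sum_jw(\omega^j)\one_{A_j}$. By Lemma \ref{L:arcs},
\[
\E^{\theta_{2n}}\langle\cH_{\theta_{2n}}\dd_{2n}F,\Gamma_{2n}\rangle
=\eta_3\sum_{j}\Big[\langle u(\omega^j),w(\omega^{j+1})\rangle-\langle u(\omega^{j+1}),w(\omega^j)\rangle\Big].
\]
Multiply by $v_{2n}$ and average over the triple. The $j$-th bracket does not involve $\omega^{j+2}$. Since $a$ has mean zero in each variable, the average of $v_{2n}$ in $\omega^{j+2}$ is $\frac13a(\omega^{j+1},\omega^j)$. The three values of $j$ contribute equally, and their sum is
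\[
\eta_3\,\E^{s,t}a(s,t)\big[\langle u(t),w(s)\rangle-\langle u(s),w(t)\rangle\big]
=2\eta_3\,\E^{s,t}a(s,t)\langle u(t),w(s)\rangle ,
\]
by the antisymmetry of $a$.

The function $v_{2n}\cH_{\theta_{2n}}\dd_{2n}F$ depends only on $\theta_1,\dots,\theta_{2n}$, so it has the same pairing with $\Gamma$ as with $\Gamma_{2n}$. Summing in $n$ and comparing with \eqref{eq:weak}, we obtain
\[
\E\Big\langle\sum_{n=1}^{2N}v_n\cH_{\theta_n}\dd_nF,\Gamma\Big\rangle=2\eta_3\,\E\langle Tf,g\rangle .
\]
By Lemma \ref{L:transfer}, the left side is at most $h_p\|f\|_p\|g\|_q$ in absolute value. Since $2\eta_3>1/5$, the first claim follows.

\para{Two candidates.}
Now let the kernels be symmetric. This time $\theta_{2n-1}$ chooses a pair $(\omega_n^0,\omega_n^1)\in\Omega^2$, and $\theta_{2n}$ selects $x_n$ from it by means of two half circles. Put $v_{2n-1}=0$ and $v_{2n}=-a_n(x_{<n};\omega_n^0,\omega_n^1)$. In the notation above,
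\[
\dd_{2n}F=\pm\tfrac12\big(u(\omega^0)-u(\omega^1)\big),\qquad
\dd_{2n}\Gamma=\pm\tfrac12\big(w(\omega^0)-w(\omega^1)\big),
\]
with the same sign. The average of $v_{2n}\langle\dd_{2n}F,\dd_{2n}\Gamma\rangle$ in $\theta_{2n-1}$ and $\theta_{2n}$ is
\[
-\tfrac14\E^{s,t}a(s,t)\langle u(s)-u(t),w(s)-w(t)\rangle=\tfrac12\E^{s,t}a(s,t)\langle u(t),w(s)\rangle .
\]
Here the two diagonal terms vanish by the cancellation of $a$, and the two mixed terms agree by symmetry. Hence
\[
\E\Big\langle\sum_{n=1}^{2N}v_n\,\dd_nF,\Gamma\Big\rangle=\tfrac12\E\langle Tf,g\rangle ,
\]
and Lemma \ref{L:transfer} gives the second claim.
\end{proof}

\begin{remark}
The growth in $k$ in Theorem \ref{T:lower} is optimal for this class of shifts, already for $X=\R$ and $p=2$. Let $\phi$ and $\psi$ be the sums of the $\varepsilon_I$ over the $I\subset[0,1)$ of generation $k-2$ and $k-1$, respectively. Put $a_I(x,y)=\phi(x)\psi(y)\pm\psi(x)\phi(y)$ for all $I\subset[0,1)$ of generation at most $k-2$, and $a_I=0$ otherwise. Then $|a|_\infty\le2$ and $\cS\psi=(k-1)\phi$.
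\end{remark}

\begin{proof}[Proof of Corollary \ref{C:two}]
The left inequality follows from Theorem \ref{T:upper}. The self-similar shifts of depth $k$ and period $r$ form a finite dimensional space of operators. It contains the identity, whose pieces are the martingale difference projections. On this space, the infimum of $|a|_\infty$ over the self-similar kernels representing an operator is a norm, so it is at most $C(d,k,r)\|\cdot\|_2$. For a symmetric or antisymmetric operator, we may replace $a$ by $a^{\sy}$ or $a^{\as}$ without increasing $|a|_\infty$. Now write
\[
\cS=\lambda\,\mathrm{Id}+\cS^{\as}+(\cS^{\sy}-\lambda\,\mathrm{Id}).
\]
The last two terms have $L^2$ norms $\mu$ and $\sigma$, and Theorem \ref{T:lower} gives the right inequality.

The classical shift is an isometry of $L^2$, with $k=2$ and $|a|_\infty=1$. It acts as the unilateral shift on the orthonormal sequence $\cS_{\rm cl}^nh_{[0,1)}$, $n\ge0$. The symmetric part of the unilateral shift has spectrum $[-1,1]$, and its antisymmetric part has norm $1$. Therefore $\lambda=0$ and $\mu=\sigma=1$, and the two theorems give the stated bounds.
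\end{proof}

\section{The constants (Theorem \ref{T:constants})}

\para{The models $\cH_k$.}
The operator $\cP\cH\cP$ is an antisymmetric convolution on $\Z/2^k\Z$. Under \eqref{eq:coding}, conditioning on $\epsilon_0,\dots,\epsilon_{l-1}$ means averaging over the translations by multiples of $2^l$, and this commutes with convolutions. So $\cH_k$ is antisymmetric and commutes with the dyadic conditional expectations.

Only one of the $k$ parts in Section \ref{S:grouping} is present. It is exhausted by kernel transforms $T$ on $\Omega=\Z/2^k\Z$ that apply $\cP\cH\cP$ at every step. Set $x_n=j$ when $\theta_n\in A_j$, and $F(\theta)=f(x)$. Then
\[
Tf(x)=\E\Big(\sum_n\cH_{\theta_n}\dd_nF\ \Big|\ x\Big),
\]
and Lemma \ref{L:transfer} gives $\|\cH_k\|_{p,X}\le h_p$. Together with Theorem \ref{T:upper}, this shows
\begin{equation}\label{eq:rho}
\rho_kh_p\le\|\cH_k\|_{p,X}\le h_p,\qquad\rho_k:=\|\cH_k\|_2=\|\cP\cH\cP\|_2 .
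\end{equation}

To estimate $\rho_k$ we may use complex functions. Let $e(\theta)=e^{2\pi i\theta}$, $u=\cP e/\|\cP e\|_2$ and $y=\pi2^{-k}$. Then $\hat u(1)=\|\cP e\|_2=y^{-1}\sin y$, and
\[
\rho_k\ge\sum_\nu\operatorname{sign}(\nu)|\hat u(\nu)|^2\ge2|\hat u(1)|^2-1\ge1-\tfrac23y^2\ge1-7\cdot4^{-k}.
\]
This proves (i).

\para{The shift $\cS_0$.}
For $k=2$, the coding \eqref{eq:coding} identifies $\varepsilon_{I_+}$ with $\one_{A_0}-\one_{A_2}$ and $\varepsilon_{I_-}$ with $\one_{A_1}-\one_{A_3}$. By Lemma \ref{L:arcs}, we have $\cP\cH\one_{A_j}=4\eta_4(\one_{A_{j+1}}-\one_{A_{j-1}})$. Since $8\eta_4=c_0$, the operator $\cP\cH\cP$ maps $\varepsilon_{I_\pm}$ to $\pm c_0\varepsilon_{I_\mp}$ and annihilates $\one_I$ and $\varepsilon_I$.

Split $\cS_0=\cS_0^{\rm ev}+\cS_0^{\rm odd}$ according to the parity of the generation of the parent $I$. We have shown that $\cH_2=c_0\cS_0^{\rm ev}$, so $\rho_2=c_0$ and \eqref{eq:rho} reads
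\begin{equation}\label{eq:half}
h_p\le\|\cS_0^{\rm ev}\|_{p,X}\le c_0^{-1}h_p .
\end{equation}
The operator $\cS_0^{\rm odd}$ is conjugate to $\cS_0^{\rm ev}$ by a dilation. This gives the right half of (ii). The left half is Theorem \ref{T:upper}.

\para{An example.}
Let $z=2^{1/p}$ and
\[
\kappa_p=\frac{2-z}{z(z-1)}=\frac{2^{1/q}-1}{2^{1/p}-1}.
\]
The intervals $I_n=[0,2^{-n})$ and $J_n=[2^{-n},2^{1-n})$ are siblings, and
\[
\cS_0\varepsilon_{J_n}=\varepsilon_{I_n}=\one_{J_{n+1}}-\one_{I_{n+1}} .
\]
Take $f=\sum_{n=1}^Nz^n\varepsilon_{J_n}$. The $J_n$ are disjoint, so $\|f\|_p^p=N$. On $J_n$, for $2\le n\le N$,
\[
\cS_0f=z^{n-1}-\sum_{l=1}^{n-2}z^l=-\kappa_pz^n+\frac z{z-1}.
\]
Therefore
\[
\|\cS_0\|_{p,\R}^p\ge\frac1N\sum_{n=2}^N\Big|\kappa_p-\frac{z^{1-n}}{z-1}\Big|^p\longrightarrow\kappa_p^p\qquad(N\to\infty).
\]
For $X=\R$ and $p\ge2$ we have $h_p=\cot(\pi/2p)$ by \textsc{Pichorides} \cite{Pic}. Hence $\kappa_p/h_p\to\pi/(2\log2)$ as $p\to\infty$, which proves (iii). \qed

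\begin{remark}
The values $\kappa_4=1+2^{1/4}+2^{1/2}$ and $h_4=1+\sqrt2$ give the counterexample to \eqref{eq:DP} stated in the introduction. The argument of \cite[Section 6]{DP} uses one angle per generation. In that coding, the coefficient attached to $I_+$ already carries the indicator of $I_+$, and a Hilbert transform in the next angle cannot move it to $I_-$. If one angle encodes two generations, their computation on four arcs does apply, and it yields the right half of \eqref{eq:half}.
\end{remark}

\section{Averaging of dyadic shifts (Theorem \ref{T:CZ})}

\para{Paraproducts.}
Let $\Pi_bf=\sum_Q\langle f\rangle_Q\Delta_Qb$, where $\langle f\rangle_Q$ is the average of $f$ and $\Delta_Qb$ is the martingale difference of $b$ on $Q$. After adding independent signs, we can recover $\Pi_b$ from a kernel transform of either parity.

\begin{lemma}\label{L:para}
For real $b\in\mathrm{BMO}$ and any dyadic grid,
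\[
\|\Pi_b\|_{p,X}+\|\Pi_b^*\|_{p,X}\le C(d,p)\,\|b\|_{\mathrm{BMO}}\min\{h_p,m_p\}.
\]
\end{lemma}

\begin{proof}
By duality it suffices to treat $\Pi_b$. As in Section \ref{S:grouping}, we may restrict to $N$ generations inside one cube. The operator becomes $\Pi f=\sum_{n=1}^Nf_{n-1}\dd_nb$ on $\Omega^N$, where $|\Omega|=2^d$. Let $(\cF_n)$ be the coordinate filtration.

Write $\dd_nb=\beta_ne_n$, where $\beta_n(x_{<n})=\max_{x_n}|\dd_nb|$, $|e_n|\le1$, and $e_n$ has mean zero in $x_n$. We have $\beta_n^2\le2^d\,\E(|\dd_nb|^2\mid\cF_{n-1})$. After dividing $b$ by $C(d)\|b\|_{\mathrm{BMO}}$, we may thus assume
\begin{equation}\label{eq:carleson}
\E\Big(\sum_{j>n}\beta_j^2\ \Big|\ \cF_n\Big)\le1\qquad(0\le n<N).
\end{equation}
In particular $\beta_j\le1$. Let $\tau_0=0$, and let $\tau_{i+1}$ be the first $n>\tau_i$ with $\sum_{\tau_i<j\le n}\beta_j^2>2$, or $N$ if there is none. Put $E_i=\{\tau_i<N\}$. By \eqref{eq:carleson} and Chebyshev's inequality,
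\begin{equation}\label{eq:sparse}
\sum_{\tau_i<j\le\tau_{i+1}}\beta_j^2\le3,\qquad
\mathbb P(E_i\setminus E_{i+1}\mid\cF_{\tau_i})\ge\tfrac12\one_{E_i}.
\end{equation}

Enlarge $\Omega$ to $\Omega\times\{-1,1\}$, with coordinates $(x_n,\zeta_n)$ and filtration $(\cF_n')$. Define
\[
u_n^i=\sum_{j\le n}\one_{\{\tau_i<j\le\tau_{i+1}\}}\beta_j\zeta_j,\qquad
F_n=\sum_iu_n^i\,f_{n\wedge\tau_{i+1}} .
\]
On the predictable set $\{\tau_i<n\le\tau_{i+1}\}$ we have
\[
F_n-F_{n-1}=u_{n-1}^i\,\dd_nf+\beta_n\zeta_nf_n .
\]
So $(F_n)$ is a martingale, and $\E(\zeta_n\dd_nF\mid\cF_{n-1}')=\beta_nf_{n-1}$. Let $T^\pm$ be the kernel transforms with kernels
\[
a_n^\pm\big((s,\zeta),(t,\zeta')\big)=e_n(x_{<n},s)\,\zeta'\pm\zeta\,e_n(x_{<n},t).
\]
These are symmetric and antisymmetric, respectively. They have mean zero in each variable and are bounded by $2$. We compute
\[
T^\pm F_N=\sum_ne_n\beta_nf_{n-1}\pm\sum_n\zeta_n\,\E(e_n\dd_nF\mid\cF_{n-1}').
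\]
Averaging over all the signs removes the second sum and leaves $\Pi f$. By Lemma \ref{L:kernel},
\begin{equation}\label{eq:PiF}
\|\Pi f\|_p\le10\min\{h_p,m_p\}\,\|F_N\|_p .
\end{equation}

It remains to estimate $F_N$. For fixed $x$, the triangle inequality, Khintchine's inequality and \eqref{eq:sparse} give
\[
\big(\E^\zeta|F_N|_X^p\big)^{1/p}\le\sqrt{3p}\sum_{i\ge0}\one_{E_i}|f_{\tau_{i+1}}|_X
\le\sqrt{3p}\,\Big(|f|_X+\sum_{i\ge1}\one_{E_i}|f_{\tau_i}|_X\Big).
\]
In the last step we used that $\tau_{i+1}=N$ on the disjoint sets $E_i\setminus E_{i+1}$. Let $w\ge0$ be a function on $\Omega^N$, and let $f^*,w^*$ be the martingale maximal functions. By \eqref{eq:sparse},
\[
\E\,\one_{E_i}|f_{\tau_i}|_Xw=\E\,\one_{E_i}|f_{\tau_i}|_Xw_{\tau_i}\le2\,\E\,\one_{E_i\setminus E_{i+1}}f^*w^* .
\]
The sum over $i$ is at most $2pq\|f\|_p\|w\|_q$ by Doob's inequality. Hence $\|F_N\|_p\le\sqrt{3p}\,(1+2pq)\|f\|_p$, and \eqref{eq:PiF} completes the proof.
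\end{proof}

\para{The representation.}
We use \textsc{Hyt\"onen}'s dyadic representation theorem in the following form \cite[Section 3]{H2}. For a Calder\'on--Zygmund operator $T$ and $f,g\in C_c^1(\R^d)$,
\begin{equation}\label{eq:rep}
(Tf,g)=\E^\omega\Big[\sum_{i,j\ge0}(\cS_\omega^{ij}f,g)+(\Pi^\omega_{T1}f,g)+(f,\Pi^\omega_{T^*1}g)\Big].
\end{equation}
Here $\omega$ labels a random dyadic grid, on which the shifts and paraproducts are defined. The shift $\cS_\omega^{ij}$ has depth $\max(i,j)+1$, and its kernels satisfy
\[
|a|_\infty\le C(d,\delta)\,\|T\|_{CZ}\,2^{-\delta\max(i,j)/2}.
\]
The BMO norms of $T1$ and $T^*1$ are at most $C(d,\delta)\|T\|_{CZ}$.

\begin{proof}[Proof of Theorem \ref{T:CZ}]
Suppose first that $T^*=-T$. Then $(Tf,g)=\frac12[(Tf,g)-(Tg,f)]$. So in \eqref{eq:rep} we may replace each operator on the right by its antisymmetric part. The resulting identity extends by linearity to $f\in C_c^1\otimes X$ and $g\in C_c^1\otimes X^*$. By Theorem \ref{T:lower}, the shifts contribute at most
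\[
C(d,\delta)\,\|T\|_{CZ}\,h_p\sum_{i,j\ge0}\big(\max(i,j)+1\big)2^{-\delta\max(i,j)/2}
\]
to the norm, and this series converges. By Lemma \ref{L:para}, the paraproducts contribute at most $C(d,\delta,p)\|T\|_{CZ}\,h_p$. They are absent if $T1=T^*1=0$.

If $T^*=T$, the same argument with symmetric parts gives $m_p$ in place of $h_p$. The general case follows from $T=T^{\as}+T^{\sy}$.
\end{proof}

\end{document}
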